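\documentclass[journal]{IEEEtran}
\usepackage{amsmath,amssymb,bbm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\ket}[1]{|{#1}\rangle}
\newcommand{\bra}[1]{\langle{#1}|}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\id}{\mathbbm{1}}
\newcommand{\Esq}{E_{\sf sq}}
\newcommand{\Ecl}{E_{\sf cl}}

\begin{document}

\title{Unbounded Squashing Systems and the Irreversibility of Full-Rank Entanglement}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The squashed entanglement of a bipartite state is an infimum of conditional mutual information over an auxiliary quantum system. Whether the dimension of this system can be bounded has been open since the measure was introduced. We show that it cannot, even for two qubits: for a state of full rank, a finite-dimensional system attains the infimum if and only if the state is separable. The cause is the $\E\log(1/\E)$ information carried by a weak pure-state signal, the effect behind the superadditivity of joint detection at low photon number. We also give a lower bound on the entanglement of formation of $n$ copies of any state, valid for every $n$, by replacing blocks of quantum systems with hard decisions. The two results together show that the entanglement cost of every entangled state of full rank strictly exceeds its squashed entanglement, and hence its distillable entanglement and its distillable key. Entanglement manipulation is therefore irreversible for almost every entangled state, in every dimension.
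\end{abstract}

\section{Background and Motivation}

{\em Can the entanglement spent on preparing a noisy quantum state be recovered from that state?} Two parties restricted to local operations and classical communication (LOCC) need $E_C(\rho)$ units of pure entanglement per copy to prepare a state $\rho$, and they can extract $E_D(\rho)$ units per copy from it~\cite{BDSW}. For pure states the two rates agree~\cite{BBPS}. For mixed states, equality has long been expected only in special cases, such as mixtures of pure states that can be told apart locally~\cite{HSS,VWW}.

The strict inequality $E_D<E_C$, called {\em irreversibility}, was first proved for a particular state by Vidal and Cirac~\cite{VC}. It is known for all bound entangled states~\cite{YHHS} and for several structured families~\cite{VDC,VWW,COF}, and in some examples it persists under operations more powerful than LOCC~\cite{WD,LR}. To our knowledge, it has not been established for almost all entangled states of a given dimension. The difficulty is that both rates are limits over an unbounded number of copies.

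The squashed entanglement $\Esq$ of Christandl and Winter~\cite{CW}, which builds on work of Tucci~\cite{Tucci}, lies between the two rates and involves only one copy of $\rho$. Its definition, however, contains an infimum over an auxiliary quantum system of arbitrary size. Whether this size can be bounded has remained open, although a hierarchy of semidefinite lower bounds is available~\cite{FF}. Beigi and Gohari studied dimension bounds for auxiliary quantum systems more generally~\cite{BG}. Recent work shows that a quantum system cannot always be compressed to a bounded size while nearly preserving its mutual information with a small reference~\cite{WCDHW,SZ}. Those theorems concern the compression of a given system. They do not by themselves decide whether some other system of finite size is optimal for a fixed state.

In this paper, we settle both questions for all states of full rank. In their study of joint-detection receivers, Chung, Guha and Zheng~\cite{CGZ} compared a quantum receiver of finite size with the unrestricted limit. We use a fact that appears in that work: a weak pure-state signal of energy $\E$ carries information of order $\E\log(1/\E)$, which dominates any effect linear in $\E$. This lets us show that a finite auxiliary system can always be improved. We then analyze a block of quantum systems through a hard decision made by a joint measurement on it, with no limit on the classical data retained. This lets us show that the resulting gap survives the limit of many copies.

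We also rely on ideas from elsewhere. Logarithmic singularities of the entropy were used by Siddhu~\cite{Siddhu} and by Singh and Datta~\cite{SD} to detect positive quantum capacity. One step of our first proof is the convexity argument of Kempf and Ness~\cite{KN}. The successive choice of measurements in our second proof follows Brand\~ao, Piani and Horodecki~\cite{BPH} and Qi and Ranard~\cite{QR}.

\section{Review of Entanglement Measures and Problem Statement}\label{sec:review}

All systems are finite dimensional and all logarithms are natural. Subscripts on an operator denote its marginals, and identity factors are omitted. For a positive semidefinite operator $\xi$, not necessarily normalized, let $H(\xi)=-\Tr\xi\log\xi$. If $\xi$ acts on $A\otimes B\otimes E$, its conditional mutual information is
\begin{equation}\label{eq:cmi}
I(A;B|E)_\xi=H(\xi_{AE})+H(\xi_{BE})-H(\xi_E)-H(\xi).
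\end{equation}
This quantity is nonnegative by strong subadditivity. It is homogeneous of degree one in $\xi$, and it is additive over summands supported on orthogonal subspaces of $E$.

\subsection{Squashed Entanglement with a Finite Auxiliary System}

An {\em extension} of a state $\rho$ on $A\otimes B$ is a state $\xi$ on $A\otimes B\otimes E$ with $\xi_{AB}=\rho$. We call $E$ the {\em squashing system}. Define
\begin{equation}
\Esq^{(D)}(\rho)=\frac12\min_{\substack{\xi_{AB}=\rho\\ \dim E=D}}I(A;B|E)_\xi .
\end{equation}
The minimum exists by compactness and does not increase with $D$. The squashed entanglement is $\Esq(\rho)=\lim_{D\to\infty}\Esq^{(D)}(\rho)$. It is convex in $\rho$, because extensions can be mixed on orthogonal subspaces of $E$.

Restricting $E$ to be classical gives
\begin{equation}
\Ecl(\rho)=\frac12\min_{\sum_kp_k\sigma_k=\rho}\ \sum_kp_kI(A;B)_{\sigma_k},
\end{equation}
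where the $\sigma_k$ are arbitrary states. Since the mutual information is continuous on the compact set of states, Carath\'eodory's theorem shows that this minimum is attained by a finite ensemble.

Our first question is: {\em Does $\Esq^{(D)}(\rho)$ reach its limit at a finite $D$?}

\subsection{Entanglement Cost and Distillation}

Restricting the $\sigma_k$ to pure states gives the entanglement of formation $E_F(\rho)\ge\Ecl(\rho)$. The entanglement cost is~\cite{HHT}
\begin{equation}\label{eq:cost}
E_C(\rho)=\lim_{n\to\infty}\frac1nE_F(\rho^{\otimes n}).
\end{equation}
Let $K_D(\rho)$ be the rate of secret key that can be distilled by LOCC against a holder of the purification. It is known~\cite{CW,CEHHOR} that
\begin{equation}\label{eq:order}
E_D(\rho)\le K_D(\rho)\le\Esq(\rho)\le E_C(\rho).
\end{equation}
Our second question is: {\em For which states is the last inequality strict?} Every such state is irreversible.

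We say that $\rho$ has {\em full rank} if its support is the tensor product of the supports of $\rho_A$ and $\rho_B$. None of the quantities above changes when $A$ and $B$ are restricted to these supports, so in the proofs we may take such a state to be positive definite.

\subsection{Organization of the Paper}

Section~\ref{sec:weak} describes the effect of a weak signal on the entropy and gives an example. Section~\ref{sec:main} states the theorem on finite squashing systems, and Section~\ref{sec:proof} proves it. Section~\ref{sec:cost} derives the lower bound on $E_F(\rho^{\otimes n})$ and deduces irreversibility. Section~\ref{sec:disc} discusses what remains open. Two elementary lemmas are proved in the appendices.

\section{Weak Signals and Conditional Mutual Information}\label{sec:weak}

An equal mixture of the coherent states $\ket{\pm\sqrt{\E}}$ has eigenvalues $(1\pm e^{-2\E})/2$. Its Holevo information is therefore $\E\log(1/\E)+O(\E)$, whereas symbol-by-symbol detection yields only $2\E+o(\E)$~\cite{CGZ}. The logarithm appears because the signal occupies a level that was previously empty. The general statement is as follows.

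\begin{lem}\label{lem:weak}
{\it Let $\xi$ and $\eta$ be positive semidefinite, and let $\Pi$ project onto the support of $\xi$. As $\E\downarrow0$,
\begin{equation}
H(\xi+\E\eta)=H(\xi)+\Tr[(\id-\Pi)\eta]\,\E\log\frac1\E+O(\E).
\end{equation}}
\end{lem}
\begin{IEEEproof}
Appendix~\ref{app:weak}.
\end{IEEEproof}

Suppose that $\ket{\psi}_{ABEF}$ purifies $\xi$, and let $\ket{*}$ be a new level of $F$. Then $\ket\psi+\sqrt{\E}\,\ket{v}_{ABE}\ket{*}_F$ purifies $\xi+\E\ket v\bra v$. This perturbation is thus a weak pure-state signal sent to the purifying system. Each entropy in~\eqref{eq:cmi} may acquire a term of order $\E\log(1/\E)$, and the signs of these terms decide whether the extension improves.

As an example, let $\Phi$ be a two-qubit Bell state and consider
\begin{equation}\label{eq:iso}
\rho_f=f\Phi+\frac{1-f}{3}(\id-\Phi),\qquad \frac12<f<1.
\end{equation}
With $p=2f-1$ we have $\rho_f=p\Phi+(1-p)\rho_{1/2}$, and $\rho_{1/2}$ is separable. Recording this decomposition in $E$, together with a product decomposition of $\rho_{1/2}$, gives $I(A;B|E)=2p\log2$. Now move a weight $\E$ of $\rho_{1/2}$ into the branch that contains $\Phi$. The marginals of $\Phi$ are invertible, so their entropies change by only $O(\E)$. By Lemma~\ref{lem:weak}, the new value is
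\begin{equation}
2p\log2-\frac{\E}{2}\log\frac1\E+O(\E),
\end{equation}
which is smaller for small $\E>0$.

\section{Strict Suboptimality of Finite Squashing Systems}\label{sec:main}

The example improves one particular extension. The following theorem says that every finite-dimensional extension can be improved.

\begin{thm}\label{thm:main}
{\it Let $\rho$ be a state of full rank. Then $\Esq^{(D)}(\rho)=\Esq(\rho)$ for some finite $D$ if and only if $\rho$ is separable.}
\end{thm}

The minimum defining $\Ecl$ is attained by a finite classical system, so we obtain the following.

\begin{cor}\label{cor:gap}
{\it Every entangled state of full rank satisfies $\Esq(\rho)<\Ecl(\rho)$.}
\end{cor}

\begin{remark}
Theorem~\ref{thm:main} applies to all the two-qubit states in~\eqref{eq:iso}. Hence no function of $\dim A$ and $\dim B$ bounds the dimension of $E$ in the definition of $\Esq$. Some hypothesis on the rank is necessary, since for a pure state the trivial extension is optimal.
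\end{remark}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

A separable state has a finite classical extension with $I(A;B|E)=0$, so only the converse needs proof. We first remove the constraint $\xi_{AB}=\rho$ with a Lagrange multiplier. We then show that a minimizer of the resulting problem must be stable against weak signals, and that this stability forces its conditional mutual information to vanish.

Let $\rho$ be positive definite. It lies in the relative interior of the set of states, where the convex function $\Esq$ has a supporting hyperplane. Thus there is a Hermitian operator $\Lambda$ on $A\otimes B$ such that $2\Esq(\sigma)\ge\Tr\Lambda\sigma$ for all states $\sigma$, with equality at $\sigma=\rho$. By homogeneity,
\begin{equation}\label{eq:G}
G(\xi):=I(A;B|E)_\xi-\Tr\Lambda\xi_{AB}\ge0
\end{equation}
for every finite-dimensional $E$ and every positive semidefinite $\xi$ on $A\otimes B\otimes E$.

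Call a nonzero $\xi$ {\em tight} if $G(\xi)=0$. Any extension of $\rho$ that attains $\Esq(\rho)$ is tight. We will prove that every tight operator has $I(A;B|E)_\xi=0$.

For a tight $\xi$, we restrict $E$ to the support of $\xi_E$, so that $\xi_E$ is invertible. We write $P$, $Q$ and $R$ for the projectors onto the supports of $\xi_{AE}$, $\xi_{BE}$ and $\xi$, respectively. As operators on $A\otimes B\otimes E$, they satisfy $R\le P$ and $R\le Q$.

\subsection{Supports of a Tight Operator}

\begin{lem}\label{lem:commute}
{\it If $\xi$ is tight, then $PQ=QP=R$.}
\end{lem}
\begin{IEEEproof}
Let $\ket v\in A\otimes B\otimes E$. Apply Lemma~\ref{lem:weak} to each of the four entropies in $G(\xi+\E\ket v\bra v)$. The entropy of $E$ has no logarithmic term, because $\xi_E$ is invertible. Since $G(\xi)=0$, we obtain
\begin{equation}
G(\xi+\E\ket v\bra v)=\bra v(\id+R-P-Q)\ket v\,\E\log\frac1\E+O(\E).
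\end{equation}
The left side is nonnegative for every $v$ and $\E>0$, so $P+Q\le\id+R$. The projectors $P-R$ and $Q-R$ therefore have a sum that is at most $\id$, which means that their ranges are orthogonal. Expanding $(P-R)(Q-R)=0$ gives $PQ=R$, and taking adjoints gives $QP=R$.
\end{IEEEproof}

\subsection{Splitting a Tight Operator}

Call a tight operator {\em minimal} if it has $I(A;B|E)_\xi>0$ and, among all tight operators with this property, has the least value of $\rank\xi_E+\rank\xi$.

\begin{lem}\label{lem:split}
{\it If $\xi$ is minimal, there are $\alpha,\beta>0$ such that
\begin{equation}\label{eq:balanced}
\Tr_AP=\alpha\id_E,\qquad \Tr_BQ=\beta\id_E .
\end{equation}
Consequently, $\Tr_{AB}R=\alpha\beta\id_E$.}
\end{lem}
\begin{IEEEproof}
We bound $G$ from above by a simpler function, find a symmetry of that function, and use the symmetry to split $\xi$.

{\em Step 1: An upper bound on $G$.} With logarithms taken on supports, let
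\begin{equation}
Y_0=Q(\log\xi_E-\log\xi_{BE})Q,\qquad Y=Y_0-Q\Lambda Q .
\end{equation}
The operator $Y_0$ acts only on $B\otimes E$. For positive semidefinite $\eta$ with $\eta=Q\eta Q$, define
\begin{equation}
\widetilde G(\eta)=H(\eta_{AE})-H(\eta)+\Tr Y\eta .
\end{equation}
Writing $D(\eta\|\xi)=\Tr\eta(\log\eta-\log\xi)$, we have
\begin{equation}
\widetilde G(\eta)-G(\eta)=D(\eta_{BE}\|\xi_{BE})-D(\eta_E\|\xi_E).
\end{equation}
The right side is nonnegative by data processing, and it vanishes at $\eta=\xi$. Hence
\begin{equation}\label{eq:sandwich}
\widetilde G(\eta)\ge G(\eta)\ge0,\qquad \widetilde G(\xi)=0 .
\end{equation}

{\em Step 2: $Y$ commutes with $P$.} Put $X=-(Q-R)Y\xi$. By Lemma~\ref{lem:commute}, $X=(Q-R)XR$, $PX=0$ and $XP=X$. For $t>0$, the operator
\begin{equation}
\eta_t=(\id+tX)\xi(\id+tX^\dagger)
\end{equation}
satisfies $\eta_t=Q\eta_tQ$. We estimate the three terms of $\widetilde G(\eta_t)$.

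Pinching $\eta_t$ by the projectors $P$ and $\id-P$ gives $\xi+t^2X\xi X^\dagger$. This pinching acts only on $A\otimes E$ and cannot decrease entropy, so Lemma~\ref{lem:weak} yields
\begin{equation}
H((\eta_t)_{AE})\le H(\xi_{AE})+O(t^2\log(1/t)).
\end{equation}
Next, $\xi^{1/2}X=0$, so $\eta_t$ has the same eigenvalues as $\xi+t^2\xi^{1/2}X^\dagger X\xi^{1/2}$. Thus $H(\eta_t)=H(\xi)+O(t^2)$. Finally,
\begin{equation}
\Tr Y\eta_t=\Tr Y\xi-2t\Tr X^\dagger X+O(t^2).
\end{equation}
Combining these estimates with~\eqref{eq:sandwich} gives
\begin{equation}
0\le\widetilde G(\eta_t)\le-2t\Tr X^\dagger X+o(t).
\end{equation}
It follows that $X=0$, that is, $(Q-R)YR=0$. Since $Y=QYQ$ is Hermitian,
\begin{equation}
Y=RYR+(Q-R)Y(Q-R).
\end{equation}
As $PR=R$ and $P(Q-R)=0$, we conclude that $[P,Y]=0$.

{\em Step 3: A symmetry acting on $E$ alone.} Let $N=\Tr_AP$, which is an operator on $E$. Taking the partial trace of $[P,Q]=0$ over $A$ gives $[N,Q]=0$.

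For operators $a$ on $A$ and $b$ on $B$, we have $[P,a\otimes b]=[P,a]\,b$. Also $\Tr_A[P,a]=0$, by cyclicity of the trace on $A$. By linearity, $\Tr_A[P,\Lambda]=0$. Therefore
\begin{equation}
\begin{split}
0=\Tr_A[P,Y]&=[N,Y_0]-Q\,(\Tr_A[P,\Lambda])\,Q\\
&=[N,Y_0].
\end{split}
\end{equation}
Since $N$ commutes with $Q$ and with $\Lambda$, it also commutes with $Y$.

{\em Step 4: Splitting.} Let $Z_1,\dots,Z_m$ be the spectral projectors of $N$. Put $\xi_k=Z_k\xi Z_k$ and $\xi'=\sum_k\xi_k$. By Step~3, $\xi'=Q\xi'Q$ and $\Tr Y\xi'=\Tr Y\xi$. A channel acting on $E$ cannot decrease the conditional entropy of $B$ given $AE$, so
\begin{equation}
H(\xi'_{AE})-H(\xi')\le H(\xi_{AE})-H(\xi).
\end{equation}
Hence $\widetilde G(\xi')\le0$, and~\eqref{eq:sandwich} gives
\begin{equation}
\sum_kG(\xi_k)=G(\xi')=0.
\end{equation}
Every $\xi_k$ is therefore tight. Since $\xi'_{AB}=\xi_{AB}$,
\begin{equation}
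\sum_kI(A;B|E)_{\xi_k}=\Tr\Lambda\xi_{AB}=I(A;B|E)_\xi>0,
\end{equation}
so some $\xi_k$ has positive conditional mutual information. Its rank is at most that of $\xi$. If $m\ge2$, its marginal on $E$ has smaller rank than $\xi_E$, which contradicts minimality. Thus $m=1$, and $N$ is a positive multiple of $\id_E$.

Exchanging $A$ and $B$ proves the second identity in~\eqref{eq:balanced}. Lastly, $\Tr_{AB}R=\Tr_A(P\Tr_BQ)=\alpha\beta\id_E$.
\end{IEEEproof}

\subsection{Nonexistence of a Minimal Operator}

We now apply Lemma~\ref{lem:split} both to the squashing system and to its purifying system.

\begin{lem}\label{lem:markov}
{\it Every tight operator satisfies $I(A;B|E)_\xi=0$.}
\end{lem}
\begin{IEEEproof}
Suppose not, and let $\xi$ be minimal. Let $\ket\psi_{ABEF}$ purify $\xi$, with $\dim F=\rank\xi$, and let $\zeta$ be its marginal on $ABF$. Complementary marginals of a pure vector have the same nonzero eigenvalues. Hence $I(A;B|F)_\zeta=I(A;B|E)_\xi$, $\rank\zeta=\rank\xi_E$ and $\rank\zeta_F=\rank\xi$. Since $\zeta_{AB}=\xi_{AB}$, the operator $\zeta$ is also minimal.

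Consider the vectors
\begin{equation}
\ket{\psi_0}=\zeta_F^{-1/2}\ket\psi,\qquad\ket{\psi_1}=\xi_E^{-1/2}\ket\psi .
\end{equation}
By the Schmidt decomposition, $\ket{\psi_0}$ has marginal $\id_F$ on $F$ and marginal $R$ on $ABE$. By Lemma~\ref{lem:split}, its marginal on $E$ is a multiple of $\id_E$. The same reasoning applied to $\zeta$ shows that the marginals of $\ket{\psi_1}$ on $E$ and on $F$ are also multiples of the identity.

Let $L=\log\zeta_F-\log\xi_E$, so that $\ket{\psi_1}=e^{L/2}\ket{\psi_0}$, and define
\begin{equation}
\varphi(t)=\log\bra{\psi_0}e^{tL}\ket{\psi_0}.
\end{equation}
The derivatives $\varphi'(0)$ and $\varphi'(1)$ are the expectations of $L$ in the normalized vectors $\psi_0$ and $\psi_1$. Both are equal to
\begin{equation}
\frac{\Tr\log\zeta_F}{\dim F}-\frac{\Tr\log\xi_E}{\dim E}.
\end{equation}
But $\varphi$ is strictly convex unless $\ket{\psi_0}$ is an eigenvector of $L$. Thus $\ket{\psi_0}$ is an eigenvector of $L$, and so is $\ket\psi$, because $\zeta_F$ commutes with $L$. This means that $\zeta_F\ket\psi=c\,\xi_E\ket\psi$ for some $c>0$.

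The Schmidt decomposition also gives $\zeta_F\ket\psi=\xi\ket\psi$. The operator $\xi-c\,\xi_E$ on $ABE$ therefore annihilates $\ket\psi$, and hence annihilates the support of $\xi$. We obtain $\xi=c\,\xi_ER$. Using $R=PQ$ and~\eqref{eq:balanced}, its partial traces are
\begin{equation}
\xi_{AE}=c\beta\,\xi_EP,\quad\ \xi_{BE}=c\alpha\,\xi_EQ,\quad\ \xi_E=c\alpha\beta\,\xi_E .
\end{equation}
In particular, $c\alpha\beta=1$. Since $\xi$, $\xi_{AE}$ and $\xi_{BE}$ are Hermitian, $\xi_E$ commutes with $R$, $P$ and $Q$. With $w=\Tr\xi$, it follows that
\begin{equation}
\begin{split}
H(\xi)&=H(\xi_E)-w\log c,\\
H(\xi_{AE})&=H(\xi_E)-w\log(c\beta),\\
H(\xi_{BE})&=H(\xi_E)-w\log(c\alpha).
\end{split}
\end{equation}
Substituting into~\eqref{eq:cmi} gives $I(A;B|E)_\xi=-w\log(c\alpha\beta)=0$, a contradiction.
\end{IEEEproof}

Now suppose that a finite-dimensional extension $\xi$ of $\rho$ attains $\Esq(\rho)$. It is tight, so $I(A;B|E)_\xi=0$ by Lemma~\ref{lem:markov}. Hayden, Jozsa, Petz and Winter~\cite{HJPW} showed that a finite-dimensional state with $I(A;B|E)=0$ has a separable marginal on $AB$. This proves Theorem~\ref{thm:main}.

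\section{A Lower Bound on the Entanglement Cost}\label{sec:cost}

Corollary~\ref{cor:gap} gives $\Esq(\rho)<E_F(\rho)$ for a single copy. Applying it to $\rho^{\otimes n}$ would not control the limit in~\eqref{eq:cost}, since the gap per copy could tend to zero. In this section we obtain a gap that is uniform in $n$. The argument works for states of any rank.

We write $S=AB$ for one pair of systems and $d=\dim S$. For an integer $q\ge1$, define
\begin{equation}
\begin{split}
\theta_q&=\sqrt{{d^5\log d}/{(2q)}},\\
\epsilon_q&=2\theta_q\log d+(1+\theta_q)\log(1+\theta_q)-\theta_q\log\theta_q .
\end{split}
\end{equation}
Note that $\epsilon_q\to0$ as $q\to\infty$.

\begin{thm}\label{thm:block}
{\it Suppose that $\Delta:=\Ecl(\rho)-\Esq(\rho)>0$. Choose $q$ with $\epsilon_q\le\Delta/2$, and let $r=\lceil4(\log d)/\Delta\rceil$. Then, for every $n\ge1$,
\begin{equation}
\frac{E_F(\rho^{\otimes n})}{n}\ge\frac{\Ecl(\rho^{\otimes n})}{n}\ge\Esq(\rho)+\frac{\Delta}{2(2q)^r}.
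\end{equation}}
\end{thm}

The chain rule expresses the correlation in $n$ copies through single-copy terms, in which earlier copies serve as the squashing system. We will show that, for a constant fraction of these terms, the earlier copies do little better than a classical squashing system.

\subsection{Replacing a Block by Hard Decisions}

We need a bound on what a single hard decision captures. It must not depend on the size of the measured block.

\begin{lem}\label{lem:hard}
{\it For every state $\tau_{ST}$, there is a two-outcome measurement on $T$ whose outcome $M$ satisfies
\begin{equation}
I(S;M)\ge\frac{\|\tau_{ST}-\tau_S\otimes\tau_T\|_1^2}{2d^5}.
\end{equation}}
\end{lem}
\begin{IEEEproof}
Appendix~\ref{app:hard}.
\end{IEEEproof}

We use the Alicki--Fannes continuity bound~\cite{AF} in the form given by Winter~\cite{Winter}. If two states on $ST$ differ by at most $2\theta$ in trace norm, then their conditional entropies $H(S|T)$ differ by at most
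\begin{equation}\label{eq:afw}
2\theta\log d+(1+\theta)\log(1+\theta)-\theta\log\theta .
\end{equation}
We also use the following bound, valid for any further systems $U$ and $V$:
\begin{equation}\label{eq:add}
|I(A;B|UV)-I(A;B|U)|\le I(S;V|U).
\end{equation}
To see this, note that the difference equals $I(S;V|U)-I(A;V|U)-I(B;V|U)$, and that each subtracted term lies between $0$ and $I(S;V|U)$.

Let $K$ be a finite classical system extending $\rho^{\otimes n}$, with pairs $S_i=A_iB_i$. Apply a uniformly random permutation to the pairs and append that permutation to $K$. The result is still an extension of $\rho^{\otimes n}$, with the same value of $I(A^n;B^n|K)$. Any further permutation of the pairs now amounts to a relabeling of $K$. For $0\le j\le n-1$, define
\begin{equation}
\begin{split}
a_j&=I(S_n;KS_1\cdots S_j),\\
b_j&=I(A_n;B_n|KS_1\cdots S_j).
\end{split}
\end{equation}
These numbers do not depend on which $j+1$ distinct pairs are used. The sequence $a_j$ is nondecreasing and lies in $[0,2\log d]$. The definition of $\Esq$ gives
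\begin{equation}\label{eq:btrivial}
b_j\ge2\Esq(\rho).
\end{equation}

\begin{lem}\label{lem:replace}
{\it If $qj\le n-1$, then
\begin{equation}
b_j\ge2\Ecl(\rho)-\epsilon_q-(a_{qj}-a_j).
\end{equation}}
\end{lem}
\begin{IEEEproof}
Write $S=AB$ for the pair $S_n$. Among the other pairs, choose disjoint blocks $T_1,\dots,T_q$ of $j$ pairs each, and measure them in order. Before step $l$, the classical data are $U_l=(K,M_1,\dots,M_{l-1})$. Given $U_l=u$, let $\tau^u$ be the state of $ST_l$, and obtain $M_l$ by applying to $T_l$ the measurement of Lemma~\ref{lem:hard} for $\tau^u$. All outcomes are classical, so
\begin{equation}
\sum_{l=1}^qI(S;M_l|U_l)=I(S;M_1\cdots M_q|K)\le\log d .
\end{equation}

Fix $l$ such that $I(S;M_l|U_l)\le(\log d)/q$, and consider the state just before step $l$. By Lemma~\ref{lem:hard} and Jensen's inequality,
\begin{equation}
\sum_u\Pr(U_l=u)\,\|\tau^u-\tau_S^u\otimes\tau_{T_l}^u\|_1\le2\theta_q .
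\end{equation}
If every $\tau^u$ is replaced by the product of its marginals, then $H(S|T_lU_l)$ becomes $H(S|U_l)$. Hence~\eqref{eq:afw} gives
\begin{equation}\label{eq:first}
I(S;T_l|U_l)\le\epsilon_q .
\end{equation}
The outcomes $M_1,\dots,M_{l-1}$ were obtained from $KT_1\cdots T_{l-1}$ while retaining $K$. By data processing,
\begin{equation}\label{eq:second}
I(S;M_1\cdots M_{l-1}|KT_l)\le a_{lj}-a_j\le a_{qj}-a_j .
\end{equation}

Applying~\eqref{eq:add} twice, with~\eqref{eq:second} and then~\eqref{eq:first}, we obtain
\begin{equation}
\begin{split}
b_j&=I(A;B|KT_l)\\
&\ge I(A;B|U_lT_l)-(a_{qj}-a_j)\\
&\ge I(A;B|U_l)-\epsilon_q-(a_{qj}-a_j).
\end{split}
\end{equation}
The system $U_l$ is a classical extension of $\rho$, so $I(A;B|U_l)\ge2\Ecl(\rho)$.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:block}]
For any systems $A',B',U$, the chain rule and strong subadditivity give
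\begin{equation}
I(AA';BB'|U)\ge I(A;B|U)+I(A';B'|UAB).
\end{equation}
Iterating this inequality, as in~\cite{CW}, yields
\begin{equation}\label{eq:chain}
I(A^n;B^n|K)\ge\sum_{j=0}^{n-1}b_j .
\end{equation}

Put $j_0=\lfloor(n-1)/(2q)^r\rfloor$ and $j_i=(2q)^ij_0$ for $0\le i\le r$. The $r$ increments $a_{j_{i+1}}-a_{j_i}$ sum to at most $2\log d$, so one of them is at most $\Delta/2$. Fix such an $i$. For every $j$ with $j_i\le j\le2j_i$, we have $qj\le j_{i+1}\le n-1$ and $a_{qj}-a_j\le\Delta/2$. Lemma~\ref{lem:replace} then gives
\begin{equation}
b_j\ge2\Ecl(\rho)-\Delta=2\Esq(\rho)+\Delta .
\end{equation}
The number of these indices is $j_i+1\ge j_0+1\ge n/(2q)^r$. Using~\eqref{eq:btrivial} for the other terms of~\eqref{eq:chain}, we find
\begin{equation}
I(A^n;B^n|K)\ge2n\Esq(\rho)+\frac{n\Delta}{(2q)^r}.
\end{equation}
Dividing by $2n$ and minimizing over classical extensions completes the proof.
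\end{IEEEproof}

\subsection{Irreversibility for States and Channels}

\begin{thm}\label{thm:irr}
{\it Every entangled state $\rho$ of full rank satisfies
\begin{equation}
E_D(\rho)\le K_D(\rho)\le\Esq(\rho)<E_C(\rho).
\end{equation}}
\end{thm}
\begin{IEEEproof}
Corollary~\ref{cor:gap} gives $\Delta>0$. Let $n\to\infty$ in Theorem~\ref{thm:block}, and use~\eqref{eq:cost} and~\eqref{eq:order}.
\end{IEEEproof}

\begin{remark}
Singular states form a set of Lebesgue measure zero, so Theorem~\ref{thm:irr} covers almost every entangled state. It also shows that adding any positive amount of white noise to a state makes it irreversible, provided that it remains entangled.
\end{remark}

The same conclusion holds for channels. Let $Q_2(\mathcal N)$ and $P_2(\mathcal N)$ be the quantum and secret-key capacities of a channel $\mathcal N$ assisted by two-way classical communication. Let $E_C(\mathcal N)$ be the entanglement cost of simulating $\mathcal N$. For a pure bipartite input $\phi$, write $\rho_\phi$ for the state obtained by sending half of $\phi$ through $\mathcal N$. The results of~\cite{TGW} and~\cite{BBCW}, respectively, give
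\begin{equation}\label{eq:channel}
\begin{split}
&Q_2(\mathcal N)\le P_2(\mathcal N)\le\max_\phi\Esq(\rho_\phi),\\
&E_C(\mathcal N)\ge E_C(\rho_\phi)\quad\text{for every }\phi .
\end{split}
\end{equation}
The maximum is attained because $\Esq$ is continuous~\cite{AF}.

\begin{cor}
{\it If $\mathcal N$ has a positive definite Choi matrix and is not entanglement breaking, then $Q_2(\mathcal N)\le P_2(\mathcal N)<E_C(\mathcal N)$.}
\end{cor}
\begin{IEEEproof}
Every $\rho_\phi$ is obtained from the Choi matrix by conjugation with an operator on the reference system. It therefore has full rank in the sense of Section~\ref{sec:review}. We may choose a maximizer in~\eqref{eq:channel} for which $\rho_\phi$ is entangled. Indeed, if a maximizer has a separable output, then the maximum is zero and is also attained by the Choi state, which is entangled. Theorem~\ref{thm:irr} applied to this $\rho_\phi$ proves the claim.
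\end{IEEEproof}

\section{Discussions}\label{sec:disc}

We showed that no finite squashing system is optimal for an entangled state of full rank. Weak signals force the supports of an optimal extension to commute, and optimality then forces its conditional mutual information to vanish. We also showed that, in any preparation of many copies, conditioning on a suitably sized block of other copies is nearly equivalent to conditioning on classical hard decisions. The gap between classical and quantum squashing therefore persists in the entanglement cost.

Several questions remain. First, we have not characterized the reversible states of deficient rank. Theorem~\ref{thm:block} does give a single-copy necessary condition for all states: if $E_D(\rho)=E_C(\rho)$, then $\Esq(\rho)=\Ecl(\rho)$. Second, our gap in Theorem~\ref{thm:block} is very small when $\Delta$ is small, and Theorem~\ref{thm:main} gives no explicit lower bound on $\Delta$. Third, Theorem~\ref{thm:main} concerns exact attainment in finite dimension. It does not decide whether an infinite-dimensional extension attains the infimum, or whether $\Esq$ can be computed to arbitrary accuracy. A bound on the rate at which $\Esq^{(D)}$ converges would answer the latter question, and would be the counterpart of the finite-blocklength bound in~\cite{CGZ}.

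\appendices

\section{Proof of Lemma~\ref{lem:weak}}\label{app:weak}

By Weyl's inequality, each eigenvalue of $\xi+\E\eta$ is within $O(\E)$ of the corresponding eigenvalue of $\xi$. Those near positive eigenvalues of $\xi$ contribute $H(\xi)+O(\E)$ to the entropy. Write the remaining ones as $\E\mu_i$, where the $\mu_i\ge0$ depend on $\E$ and are bounded. Their contribution is
\begin{equation}
\sum_i\Big(\E\mu_i\log\frac1\E-\E\mu_i\log\mu_i\Big)=\Big(\sum_i\mu_i\Big)\E\log\frac1\E+O(\E).
\end{equation}
Let $\Pi_\E$ be the spectral projector of these small eigenvalues. For small $\E$ they are separated from the rest of the spectrum by a fixed gap, so $\Pi_\E=\id-\Pi+O(\E)$. Since $\xi(\id-\Pi)=0$, we have $\Pi_\E\xi\Pi_\E=O(\E^2)$. Hence
\begin{equation}
\E\sum_i\mu_i=\Tr\Pi_\E(\xi+\E\eta)\Pi_\E=\E\Tr[(\id-\Pi)\eta]+O(\E^2),
\end{equation}
which proves the lemma.

\section{Proof of Lemma~\ref{lem:hard}}\label{app:hard}

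Let $\Gamma_1,\dots,\Gamma_{d^2}$ be a Hermitian basis of the operators on $S$, orthonormal for the Hilbert--Schmidt inner product. Then $\|\Gamma_i\|_\infty\le1$ and $\|\Gamma_i\|_1\le\sqrt d$. Expand
\begin{equation}
\tau_{ST}-\tau_S\otimes\tau_T=\sum_i\Gamma_i\otimes X_i,
\end{equation}
where the $X_i$ are Hermitian. By the triangle inequality, some index $i$ satisfies
\begin{equation}
\|X_i\|_1\ge d^{-5/2}\|\tau_{ST}-\tau_S\otimes\tau_T\|_1 .
\end{equation}
Measure $T$ with the projector onto the positive eigenspace of $X_i$ and its complement, and label the outcomes $M=+1$ and $M=-1$. The observable $\Gamma_i\otimes M$ has norm at most one. Its expectations in $\tau_{SM}$ and in $\tau_S\otimes\tau_M$ differ by $\|X_i\|_1$. Pinsker's inequality now gives
\begin{equation}
I(S;M)\ge\frac12\|\tau_{SM}-\tau_S\otimes\tau_M\|_1^2\ge\frac12\|X_i\|_1^2,
\end{equation}
and the lemma follows.

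\end{document}
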